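\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\theoremstyle{change}
\newtheorem{claim}{\hskip-0.2cm}[section]
\def\proof{\noindent{\bf Proof.}\ }
\def\qed{\hfill\vrule height4pt width4pt depth0pt\medskip}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\Pc}{\mathcal P}
\newcommand{\w}{\omega}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Unobstructed linear series in low codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that there is an absolute constant $\varepsilon>0$ with the following property. For large $g$ and all $r$ and $d$, every component of the space of curves of genus $g$ with a $g^r_d$ whose image in $\M_g$ has codimension at most $g^{1/2+\varepsilon}$ is generically unobstructed. In particular it is generically reduced, of the expected dimension. The same holds for the Hilbert scheme of smooth curves in $\PP^r$.
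\end{abstract}

\section{Introduction}

Let $\G^r_d$ be the stack of triples $(C,L,V)$, where $C$ is a smooth complex projective curve of genus $g$, $L$ is a line bundle of degree $d$, and $V\subseteq H^0(L)$ has dimension $r+1$. Put $\rho:=g-(r+1)(g-d+r)$. Call $(C,L,V)$ {\it unobstructed} if no nonzero element of
$$V\otimes H^0(\w_C\otimes L^{-1})$$
vanishes to order two along the diagonal of $C\times C$. At such a point $\G^r_d$ is smooth of dimension $3g-3+\rho$; see \cite{AC} and \cite{ACG}, Ch.~XXI. When $V$ embeds $C$, the condition says that $H^1(N_{C/\PP^r})=0$.

By the Gieseker--Petri theorem, the components of $\G^r_d$ that dominate $\M_g$ are generically unobstructed. Other components can be too large, or everywhere nonreduced \cite{Mu}. Our main result, Theorem~\ref{main}, says that neither happens to a component whose image in $\M_g$ has codimension at most $g^{1/2+\varepsilon}$. Here $g$ is large, and neither $\varepsilon$ nor the bound on $g$ depends on $r$ or $d$.

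The problem of extending Brill--Noether theory to low codimension was posed by Harris \cite{H}, pp.~142--143. He conjectured that a component of the Hilbert scheme has the expected dimension if its image in $\M_g$ has codimension at most $\beta(g)$, for a function $\beta$ growing linearly. The specific values proposed for $\beta$ are too large \cite{BF}, \cite{Ke}. As for the loci $\M^r_{g,d}\subset\M_g$ of curves carrying a $g^r_d$, Pflueger \cite{Pf} showed that some component has the expected codimension when $0<-\rho\leq g-3$. That all components do was known for $-\rho\leq3$ and $g\geq12$, by work of Eisenbud and Harris \cite{EH2}, Edidin \cite{Ed} and Steffen \cite{St}; see the survey \cite{Vo}.

We obtain Harris's conclusion, strengthened to unobstructedness, with $\beta(g)=g^{1/2+\varepsilon}$. We do not reach a linear $\beta$, and our $\varepsilon$ is very small. Passing $\sqrt g$ has a concrete consequence, though: the maximal Brill--Noether loci of \cite{AHK} have $-\rho\leq\sqrt g+1$, so Corollary~\ref{cor} applies to all of them in large genus.

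Given a line bundle on a pointed curve, we consider its ramification weight at the point, and the tensors that vanish doubly on the diagonal, which we call relations. A subvariety of codimension $c$ in $\M_g$ has a nonzero class if $3c<g$. By Harer stability, it then degenerates to a curve of genus $h$ with any prescribed chain of elliptic curves attached, for any $h>3c$. Proposition~\ref{exact} shows that an obstruction survives along such a chain for a number of steps at most proportional to the weight in genus $h$.

The obvious bound for that weight, with $h$ about $3c$, has order $c^2$. It gives the theorem only for $c$ up to a small multiple of $\sqrt g$. To go further we prove that large weights decay as the genus grows (Proposition~\ref{decay}). The reason is a conflict between two counts. Deformation theory says that being a relation is at most $g+c$ conditions. If the weight barely changes along a chain, then each elliptic curve imposes on average almost $3/2$ conditions.

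Following the order of a tensor through a degeneration is the idea of Eisenbud and Harris \cite{EH1}, and the use of elliptic chains for it is due to Welters \cite{We}. The homology of $\ol\M_g$ was applied to Brill--Noether loci by Edidin \cite{Ed}. Our use of Chern forms is in the spirit of Keel and Sadun \cite{KS}, and the count of valuations in Lemma~\ref{rank} is akin to the tropical independence of Jensen and Payne \cite{JP}.

Section~\ref{s2} introduces weights and relations. In Section~\ref{s3} we produce the degenerations, and in Section~\ref{s4} we study what one elliptic component does to a relation. Section~\ref{s5} bounds the weights, and Section~\ref{s6} contains the main theorem.

\section{Setup}\label{s2}

\begin{claim}\label{weights}{\rm({\it Weights})
Let $\Pc_g\to\M_{g,1}$ be the relative Picard variety of degree $g-1$. It has dimension $4g-2$. For $(C,P,L)\in\Pc_g$ put $L^\dagger:=\w_C(P)\otimes L^{-1}$. Let $\Gamma(L)$ and $\Gamma(L^\dagger)$ be the spaces of sections over $C-P$, and let
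$$a_1>a_2>\cdots\qquad\text{and}\qquad b_1>b_2>\cdots$$
be the orders at $P$ of their nonzero elements. By Riemann--Roch, the $a_i$ and the $-b_j$ partition $\ZZ$, and $a_i=-i$ for large $i$. So the pairs $(i,j)$ with $a_i+b_j>0$, the {\it boxes}, form a Young diagram. Its rows and columns have lengths
$$\lambda_i=a_i+i\leq g\qquad\text{and}\qquad\lambda_j^*=b_j+j-1\leq g.$$
The number of boxes is the {\it weight} $\wt(L)\leq g^2$. It is upper semicontinuous on $\Pc_g$. The hook length of the box $(i,j)$ is $a_i+b_j$, so $a_i+b_j\leq\wt(L)$. Replacing $L$ by $\w_C\otimes L^{-1}$ transposes the diagram.}
\end{claim}

\begin{claim}{\rm({\it Relations})
A nonzero $\phi\in\Gamma(L)\otimes\Gamma(L^\dagger)$ has an expansion $\sum\phi_{ab}x^ay^b$ at $(P,P)$. Its {\it level} is the least $\ell=a+b$ that occurs, and its {\it leading form} is the sequence $(\phi_{a,\ell-a})_{a\in\ZZ}$, defined up to a factor. The tensors of level at least $1$ form a space of dimension $\wt(L)$.

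We call $\phi=\sum s_i\otimes s_i^\dagger$ a {\it relation} if it vanishes to order two along the diagonal, that is, if locally $\sum s_is_i^\dagger=\sum s_i's_i^\dagger=0$. A nonzero relation has rank at least 3, because two independent sections have a nonzero wronskian. Let $d_\ell$ be the dimension of the space of relations of level at least $\ell$.

For an irreducible closed $W\subseteq\Pc_g$, let $\wt(W)$ and $d_\ell(W)$ denote the values at a general point.}
\end{claim}

\begin{claim}\label{conormal}{\bf Proposition.}
We have $\wt(W)-d_1(W)\leq\codim W$.
\end{claim}

\proof Let $\Sigma$ be the sheaf of differential operators of order at most one on $L$ whose symbol vanishes at $P$. The tangent space of $\Pc_g$ is $H^1(\Sigma)$. A tensor $\phi$ of level at least 1 defines a homomorphism $\Sigma\to\w_C$, $D\mapsto\sum s_i^\dagger Ds_i$, hence a cotangent vector $\mu(\phi)$. This vector is zero exactly when $\phi$ is a relation.

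Let $s$ have order $a$. Along $\xi\in H^1(\Sigma)$, it extends as a section of $L(-aP)$ if and only if $\xi s=0$ in $H^1(L(-aP))$. By duality, this means that $\mu(s\otimes s^\dagger)$ kills $\xi$ for all $s^\dagger$ of order greater than $-a$. At a general point of $W$ the orders are locally constant on $W$, so every $s$ extends along every tangent vector to $W$. Thus the image of $\mu$ is conormal to $W$.\qed

\section{Subvarieties of small codimension}\label{s3}

\begin{claim}{\rm({\it Essential subvarieties})
Let $\M_g^1$ parameterize pointed curves with a nonzero tangent vector at the point. Cohomology has rational coefficients. We use Harer's stability theorem \cite{Har}, in the range of \cite{Bo}: if $g\geq h\geq3c+1$, the natural maps
$$H^{2c}(\M_g)\to H^{2c}(\M_g^1)\to H^{2c}(\M_h^1)$$
are injective. Call an irreducible closed $Z\subseteq\M_{g,1}$ {\it essential} if its class has nonzero pullback to $\M_g^1$.}
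\end{claim}

\begin{claim}\label{nonzero}{\bf Proposition.}
Let $Z\subseteq\M_g$ be irreducible and closed, of codimension $c$, with $g\geq\max(4,3c+1)$. Then its preimage in $\M_{g,1}$ is essential.
\end{claim}

\proof It is enough to show that $[Z]\neq0$ in $H^{2c}(\M_g)$. Let $\mathbb E$ be the Hodge bundle, and write $c_i=c_i(\mathbb E)$. The class $c_gc_{g-1}$ vanishes on the normalization of each boundary divisor of $\ol\M_g$ \cite{Fa}. If $[Z]=0$, then $[\ol Z]$ is a sum of classes pushed forward from these normalizations, by \cite{De}, Cor.~8.2.8. So it suffices to prove
\begin{equation}\label{pos}
\int_{\ol Z}c_g\,c_{g-1}\,c_1^{\,g-2-c}>0.
\end{equation}
Chern numbers of canonically extended Hodge bundles with unipotent local monodromy are the integrals of the Chern forms of the Hodge metric (\cite{Ko}, Thm.~5.20). We apply this on a resolution of a level cover of $\ol Z$.

The Chern forms of $\mathbb E$ at a point of the Siegel space agree with those of the dual tautological bundle at a point $[H]$ of the Lagrangian Grassmannian. On the latter, $c_gc_{g-1}$ is the class of the variety of Lagrangians that contain a fixed isotropic plane $U$. Its conormal space at $[H]$ is $U\cdot H\subset{\rm Sym}^2H$, of dimension $2g-1$. The invariant form in this class is the average of the translates of the variety. Hence, at $[H]$, it is a positive multiple of the average over all planes $U\subset H$ of the volume forms of the spaces $U\cdot H$.

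So the integrand of (\ref{pos}) is nonnegative. Let $C$ be a general point of $Z$, and $\mathcal N\subset H^0(\w_C^2)$ the conormal space there. As $c<g-2$, the curve is not hyperelliptic, so the form $c_1$ is positive at $C$. Let $D$ be a general effective divisor of degree $g-2$. Then $U:=H^0(\w_C(-D))$ is a pencil with base locus $D$. By the pencil trick, $U\cdot H^0(\w_C)$ maps injectively to $H^0(\w_C^2(-D))$. This space meets $\mathcal N$ trivially, since $\dim\mathcal N\leq\deg D$. Thus the integrand is positive at $C$.\qed

\begin{claim}\label{tail}{\bf Proposition.}
Let $Z\subseteq\M_{g,1}$ be essential of codimension $c$, and let $g>h\geq\max(2,3c+1)$. Fix any stable two-pointed curve $(Y,Q,P)$ of genus $g-h$. Then the set of $(X,Q)\in\M_{h,1}$ such that $(X\cup_QY,P)\in\ol Z$ contains an essential subvariety of codimension $c$.
\end{claim}

\proof Let $\iota\colon\M_{h,1}\to\ol\M_{g,1}$ attach $Y$. The refined pullback $\iota^![\ol Z]$ is represented by a cycle of codimension $c$ supported on the set in question. Over $\M_h^1$ we can use the tangent vector to smooth the node $Q$, and we can smooth $Y$ in a fixed way. This deforms $\iota$ to the stabilization map $\M_h^1\to\M_g^1\to\M_{g,1}$. By stability the cycle has nonzero class on $\M_h^1$. Hence so does one of its components.\qed

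\section{Elliptic components}\label{s4}

\begin{claim}\label{aspects}{\rm({\it Aspects})
Consider a family of pointed curves over $\CC[[t]]$ with smooth generic fiber $(C,P)$ and special fiber a chain $X\cup E_1\cup\dots\cup E_n$. Here $(X,P_0)$ is smooth and $(E_i,Q_i,P_i)$ is elliptic, with $P_i-Q_i$ not torsion. The point $P_{i-1}$ is glued to $Q_i$, and $P$ specializes to $P_n$.

After base change, a line bundle $L$ of degree $g-1$ on $C$ extends to the family with degree 1 on each $E_i$. Write $L|_{E_i}=M_i(Q_i)$. Then $L^\dagger$ restricts to $M_i^{-1}(P_i)$ on $E_i$, and to $L_X^\dagger$ on $X$, where $L_X:=L|_X$.

A nonzero section or tensor, scaled by a suitable power of $t$, has a nonzero restriction to a given component, its {\it aspect}. The aspects of the elements of a finite-dimensional space form a space of the same dimension. Aspects of relations are relations.

The {\it exit} order, level and form of an aspect are its order, level and leading form at $P_i$. The {\it entry} order and level are the negatives of the order and level at $Q_i$. The {\it entry} form is the leading form at $Q_i$, with the coefficient of $x^{-a}y^{-b}$ indexed by $a$.}
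\end{claim}

\begin{claim}\label{node}{\bf Lemma.}
The entry level of a tensor on $E_i$ is at most its exit level on the preceding component. If they are equal, the two forms are proportional. The same inequality holds for orders of sections.
\end{claim}

\proof Let $xx'=t^e$ be the equation of the node, with $x$ a parameter at $P_{i-1}$. Expand the tensor as $\sum\phi_{ab}(t)x^ay^b$, and let $v_{ab}$ be the valuation of $\phi_{ab}$. The first aspect consists of the terms minimizing $v_{ab}$, and the second of those minimizing $v_{ab}+e(a+b)$. So $a+b$ is no larger on a term of the second kind than on a term of the first. If a value of $a+b$ occurs in both kinds, the terms with that value are the same. Sections are treated in the same way.\qed

\begin{claim}\label{ell}{\rm({\it Sections on an elliptic component})
Drop the index $i$. Let $\sigma_a$ span $H^0(L|_E(aQ-aP))$, and let $\tau_b$ span $H^0(L^\dagger|_E(bQ-bP))$. Call $E$ {\it special, of index} $\nu$, if $M\cong\mathcal O(\nu P-\nu Q)$.

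The entry and exit orders of $\sigma_a$ are both $a$, and those of $\tau_b$ are both $b$, with two exceptions when $E$ is special. Then $\sigma_{\nu-1}=\sigma_\nu$ has entry order $\nu-1$ and exit order $\nu$, and $\tau_{-\nu}=\tau_{1-\nu}$ has entry order $-\nu$ and exit order $1-\nu$. Up to scalars, these are the only sections whose exit order exceeds their entry order. Any space of sections has a basis with distinct entry orders and distinct exit orders. Using such bases we get the following.
\begin{enumerate}
\item The decreasing sequence of exit orders of a space of sections is termwise at most that of its entry orders. The only exception is that one term may be larger by 1 if $E$ is special.
\item The exit level of a relation is at most its entry level. Otherwise it would have the form $\sigma_\nu\otimes\tau+\sigma\otimes\tau_{-\nu}$, of rank at most 2.
\item If $|\ell|\geq2$, a tensor with entry and exit levels both equal to $\ell$ has the form $\sum c_a\sigma_a\otimes\tau_{\ell-a}$.
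\end{enumerate}
A relation as in (3) will be called {\it steady}. From now on put $m:=\ell-1$.

Write $E=\CC/\Lambda$, with $Q=0$ and $P=\delta$. Let $\vartheta$ be the odd theta function, with $\vartheta'(0)=1$, and put
$$\psi(x):=\frac{\vartheta(x-\delta)}{\vartheta(x)},\quad
F(x,u):=\frac{\vartheta(x+u)}{\vartheta(x)\vartheta(u)},\quad
\zeta:=\frac{\vartheta'}{\vartheta},\quad\chi:=\frac{\vartheta''}{2\vartheta}.$$
Let $M$ correspond to the point $-z$, and set $u_a:=a\delta+z$ and $v_a:=m\delta-u_a$. As meromorphic sections of $M$ and $M^{-1}$, we may take
$$\sigma_a=\psi^aF(x,u_a),\qquad\tau_{\ell-a}=\psi^{m-a}F(x,v_a).$$
If $E$ is not special, the tensor in (3) has entry form $(c_a)$ and exit form $(c_aF(\delta,u_a)F(\delta,v_a))$.

If $E$ is special, take $z=-\nu\delta$ and read $F(x,0)$ as $1$. The formula for the exit form still holds. The entry form is $(c_a)$ with the terms $c_\nu$ and $c_{\nu+m}$ replaced by zero. We call these two coefficients {\it hidden}, and we call the four indices $\nu-1,\nu,\nu+m,\nu+m+1$ {\it exceptional}.}
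\end{claim}

\begin{claim}\label{six}{\bf Lemma.}
Let $|\ell|\geq2$. If $\sum c_a\sigma_a\otimes\tau_{\ell-a}$ is a relation, then $\sum c_af(a)=0$ for each function $f$ in the list
\begin{equation}\label{rows}
1,\quad a,\quad\zeta(u_a),\quad\zeta(v_a),\quad a\big(\zeta(u_a)+\zeta(v_a)\big),\quad\chi(u_a)-\chi(v_a).
\end{equation}
If $E$ is special, the list is read as $(0,0,1,0,\nu,0)$ at $a=\nu$, and as $(0,0,0,1,\nu+m,0)$ at $a=\nu+m$.
\end{claim}

\proof Put $\Phi_a:=F(x,u_a)F(x,v_a)$. The addition formula gives
$$\Phi_a=F(x,m\delta)\big(\zeta(u_a)+\zeta(v_a)+\zeta(x)-\zeta(x+m\delta)\big).$$
So $\sum c_a\Phi_a=0$ yields the equations for $1$ and for $\zeta(u_a)+\zeta(v_a)$. The second condition for a relation is
$$\frac{\psi'}{\psi}\sum c_aa\Phi_a+\sum c_aF'(x,u_a)F(x,v_a)=0.$$
Its coefficient of $x^{-3}$ gives the equation for $a$. Its residue at $x=\delta$ then gives the equation for the fifth function, because $F(\delta,m\delta)\neq0$. So the first sum vanishes, and hence so does the second. Now
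$$F(x,u)=x^{-1}+\zeta(u)+(\chi(u)+{\rm const})\,x+\cdots,$$
so the coefficients of $x^{-2}$ and $x^{-1}$ in the second sum give the equations for the fourth and sixth functions. With $F(x,0)$ read as 1, the same computation gives the stated values at the hidden indices.\qed

\begin{claim}\label{fixed}{\bf Lemma.}
Fix $\ell\geq2$ and a nonzero sequence $(\gamma_a)$ of finite support.
\begin{enumerate}
\item For very general $(E,Q,P,M)$, no steady relation of level $\ell$ has entry form $\gamma$.
\item Fix $\nu$, and suppose there is such a relation for very general $(E,Q,P)$, special of index $\nu$. Then $\gamma_\nu=0$, and $\gamma$ is invariant under $a\mapsto2\nu+m-a$. For very general $(E,Q,P)$, the exit form has the same symmetry and is nonzero at $\nu$.
\end{enumerate}
\end{claim}

\proof The function $\sum\gamma_a\zeta(a\delta+z)$ of $z$ has a pole, so it is not identically zero. This proves Statement 1.

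For Statement 2, shift the indices so that $\nu=0$. By \ref{ell}, $\gamma_0=\gamma_m=0$. The third and fourth equations of Lemma~\ref{six} give
$$c_0=-\sum\gamma_a\zeta(a\delta),\qquad c_m=-\sum\gamma_a\zeta((m-a)\delta).$$
Put $\gamma^-_a:=\gamma_a-\gamma_{m-a}$. The fifth equation becomes $\sum\gamma_a^-\,a\,\zeta(a\delta)=0$, identically in $\delta$. The functions $\zeta(a\delta)$ for $a\geq1$ are linearly independent, as their poles show, and $\zeta$ is odd. Hence $\gamma^-_{-a}=-\gamma^-_a$. As also $\gamma^-_{m-a}=-\gamma^-_a$, the sequence $\gamma^-$ has period $m$, so it is zero.

Thus $\gamma$ is symmetric, $c_0=c_m$, and the exit form is symmetric. If $c_0$ were identically zero, $\gamma$ would be even. It would then be periodic, hence zero.\qed

For the next lemma, fix $\ell$ with $|\ell|\geq2$ and a finite set $I\subset\ZZ$ without exceptional indices. Let $\mathcal R\subseteq\CC^I$ be the annihilator of the space of $(c_a)_{a\in I}$ that define relations. Up to a common factor, our tensors $\sigma_a\otimes\tau_{\ell-a}$ have leading coefficient 1 at $Q$. So $\mathcal R$ depends algebraically on $(E,Q,P,M)$. It contains the six functions (\ref{rows}).

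\begin{claim}\label{rank}{\bf Lemma.}
Let $k\subset\CC$ be a countable algebraically closed field. Let $U\subset\CC^I$ be a subspace of dimension $u$, defined over $k$ and containing the functions $1$ and $a$. Assume $|I|\geq6u+100$.
\begin{enumerate}
\item If $(E,Q,P)$ is a generic point of $\M_{1,2}$ over $k$, then $\dim(U+\mathcal R)\geq u+4$, whatever $M$ is.
\item If $M$ is generic over a field of definition of $(E,Q,P)$ containing $k$, then $\dim(U+\mathcal R)\geq u+2$.
\end{enumerate}
\end{claim}

\proof For Statement 1, let $\FF$ be the completed algebraic closure of $\CC((t))$. By genericity, we can embed a field of definition of $(E,Q,P,M)$ in $\FF$, over $k$, so that $E$ becomes a Tate curve $\FF^*/q^\ZZ$. Writing $\delta$ and $z$ multiplicatively, we can arrange that $|\delta|<1$ and $|q|<|\delta|^D$, where $D$ exceeds $|m|$ and the diameter of $I$. Indeed, these conditions define an analytic open set, which countably many proper subvarieties cannot cover.

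Lemma~\ref{six} holds with Tate's theta function, by the same proof. On the annulus $|q|<|X|<1$ we have, up to additive constants,
$$\zeta(X)=-\sum_{j\neq0}\frac{X^j}{1-q^j},\qquad\chi(X)=-\sum_{j\neq0}\frac{q^jX^j}{(1-q^j)^2}.$$
Replacing $X$ by $qX$ changes $\zeta$ by a constant, and $\chi$ by a constant minus $\zeta$. Also, $\zeta$ is odd and $\chi$ is even.

As $a$ runs through $I$, each of $u_a$ and $v_a$ crosses at most one of the circles $|X|\in|q|^\ZZ$. So, after removing at most two indices, $I$ splits into at most three parts on which both stay in fixed open annuli. Some part $I'$ has more than $2u+32$ elements.

Suppose that a nontrivial combination of the last four functions in (\ref{rows}) lies in $U\otimes_k\FF$. On $I'$ it is an affine function of $a$ plus
$$f(a)=\sum_{j\neq0}(\alpha_j+\beta_ja)\,\delta^{ja}.$$
Here $(1-q^j)^2\alpha_j$ and $(1-q^j)^2\beta_j$ are fixed linear combinations, not both trivial, of $z_1^j$, $(qz_1)^j$, $z_2^j$ and $(qz_2)^j$, where $z_1/z_2\in\delta^mq^\ZZ$. These four bases have distinct absolute values.

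Put $\mu_j:=\max(|\alpha_j|,|\beta_j|)$. Then $\ZZ-\{0\}$ is a union of at most eight intervals, possibly points, on which $\log\mu_j$ is affine. So the upper convex hull of the points $(j,\log\mu_j)$ has at most 16 vertices. Hence, for all but 16 values of $a\in I'$, the maximum of $\mu_j|\delta|^{ja}$ is attained at a single $j$, which is a vertex. For each vertex $j$, at most one integer $a$ has $|\alpha_j+\beta_ja|<\mu_j$. Thus
$$|f(a)|=\max_{j\neq0}\mu_j|\delta|^{ja}$$
for more than $2u$ values of $a\in I'$. The logarithm of the right side is convex in $a$ and constant on no interval, so it takes each value at most twice.

Therefore the $f(a)$ have more than $u$ distinct nonzero absolute values, and so span a $k$-vector space of dimension greater than $u$. This is impossible, because $f\in U|_{I'}\otimes_k\FF$.

For Statement 2, we may regard $z$ as a variable. For $\gamma\in U^\perp$ put $f_\gamma(z):=\sum\gamma_a\zeta(a\delta+z)$, which is an elliptic function. It is enough to find $\gamma,\gamma'\in U^\perp$ such that
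$$f_{\gamma'}(z)f_\gamma(z-m\delta)\not\equiv f_\gamma(z)f_{\gamma'}(z-m\delta).$$
Choose $\gamma\neq0$ with at most $u+1$ nonzero terms. For all but $3(u+1)$ indices $a$, the function $f_\gamma(z)$ is finite at $z=-a\delta$, and $f_\gamma(z-m\delta)$ is finite and nonzero there.

For all but $u$ indices $a\in I$, there is $\gamma'\in U^\perp$ with $\gamma'_a\neq0=\gamma'_{a+m}$. Indeed, each failure gives a vector of $U$ supported on $\{a,a+m\}$ and nonzero at $a$, and these vectors are independent. For an index satisfying both conditions, the left side has a pole at $-a\delta$ and the right side does not.\qed

\section{The decay of the weight}\label{s5}

Let $\Omega(g,c)$ be the maximum of $\wt(W)$ over the irreducible closed $W\subseteq\Pc_g$ whose image in $\M_{g,1}$ is essential of codimension $c$. Thus, at a general point of an essential subvariety of codimension $c$, every line bundle has weight at most $\Omega(g,c)$.

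\begin{claim}\label{decay}{\bf Proposition.}
There are absolute constants $\theta>0$ and $g_0$ such that, if $g\geq g_0$ and $h:=\lceil g/10\rceil\geq3c+1$, then
$$\Omega(g,c)\leq\max\Big(g\log^2g,\ \frac{\Omega(h,c)}{1+\theta}\Big).$$
\end{claim}

\proof Put $\kappa:=10^{-5}$, $K:=10^{16}$, $\eta:=10^{-21}$ and $\theta:=\eta/16$. Throughout, $g$ is large. Let $W$ attain $\Omega:=\Omega(g,c)$, and suppose the inequality fails.

Set $n:=g-h$. Choose a chain $E_1\cup\dots\cup E_n$ whose $2n$ moduli are algebraically independent over $\mathbb Q$. By Proposition~\ref{tail}, a general $(C,P,L)\in W$ degenerates as in \ref{aspects}, with $(X,P_0)$ general in an essential subvariety of codimension $c$. So
$$\Omega>g\log^2g\qquad\text{and}\qquad\wt(L_X)<(1+\theta)\Omega.$$

\noindent\emph{Step 1: A block of boxes whose orders move little.}

Let $\Delta_i$ and $\Delta_j^*$ be the amounts by which the $i$-th row and $j$-th column of the diagram of $L_X$ exceed those of $L$. By Lemma~\ref{node} and \ref{ell}(1), the negative $\Delta_i$ add up to at least $-n$. So the positive ones add up to at most $\theta\Omega+n\leq2\theta\Omega$. The same holds for the $\Delta_j^*$.

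After transposing, we may assume that $\lambda_j^*\leq\lambda_i$ for at least half of the boxes of $L$. Call such a box {\it good} if also $\Delta_i\leq\eta\lambda_i$ and $\Delta_j^*\leq\eta\lambda_j^*$. Each of these two conditions fails for at most $\Omega/8$ boxes, so at least $\Omega/4$ boxes are good.

Sort the rows into classes $w\leq\lambda_i<17w/16$, with $w$ a power of $17/16$. There are at most $20\log g$ classes. So some class has at least $\Omega/(160\log g)$ good boxes, making up at least $1/8$ of its boxes. At least $g\log g/(320w)$ rows of this class contain a good box. Each of them has $i\leq\lambda_i<2w$, so $g/w^2\to0$. Also, some row of the class has at least $w/8$ good boxes.

Put $s:=\lceil w/20\rceil$, $p:=\lceil Kg/s\rceil$ and $N:=ps$. Then
\begin{equation}\label{sizes}
Kg\leq N\leq2Kg,\qquad p\geq K,\qquad p/s\to0.
\end{equation}
We can select $p$ rows of the class and $s$ columns with $j\leq w$, each containing a good box of the class. Every selected row meets every selected column in a box. The selected orders $a_i$ and $b_j$ lie in $[-2w,2w]$, and the selected $\Delta_i$ and $\Delta_j^*$ are at most $2\eta w\leq40\eta s$.

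For each selected $i$, consider the $i$-dimensional space of sections of order at least $a_i$. Choose in it a section whose aspect on $X$ is general, and let $V\subset\Gamma(L)$ be the span of these $p$ sections. The orders of $V$ are termwise at least the selected $a_i$.

The orders of the aspect of $V$ on $X$ are termwise at most the selected $a_i+\Delta_i$. Indeed, the sections of $L_X$ of larger order form a space of dimension $i-1$, and the aspects chosen for the indices $\geq i$ are independent modulo that space. Define $V^\dagger\subset\Gamma(L^\dagger)$ from the selected columns in the same way.

All tensors in $V\otimes V^\dagger$ have level at least 1. Let $\mathcal K$ be the space of relations among them, and $R$ its codimension. By Proposition~\ref{conormal},
\begin{equation}\label{upper}
R\leq g+c\leq1.04\,g.
\end{equation}

\noindent\emph{Step 2: Moves and holes.}

For $0\leq i\leq n$, let $A_i$ and $B_i$ be the sets of orders at $P_i$ of the aspects of $V$ and $V^\dagger$. We pass from $(A_{i-1},B_{i-1})$ to $(A_i,B_i)$ by {\it moves}, each changing one element by 1. Repetitions are allowed along the way, and we make all the moves in $B$ before those in $A$.

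By Lemma~\ref{node} and \ref{ell}, we can make all moves downward, with two exceptions when $E_i$ is special. We move $\nu-1$ to $\nu$ in $A$ if $\sigma_\nu$ lies in the aspect of $V$, and we make the analogous move in $B$ if $\tau_{-\nu}$ lies in the aspect of $V^\dagger$.

Let $G$ be the number of special components. By Step 1, the sum of $A_0$ exceeds that of $A_n$ by at most $40\eta N$, and likewise for $B$. Hence each of $A$ and $B$ has
\begin{equation}\label{moves}
\text{at most $G+40\eta N$ downward moves, and at most $3g$ moves in all.}
\end{equation}

At the point $P_i$, let $j_\ell\leq p$ be the number of pairs in $A_i\times B_i$ with sum $\ell$. Let $D_\ell$ be the dimension of the part of level at least $\ell$ in the aspect of $\mathcal K$. Put
$$H_\ell:=\sum_{\ell'\geq\ell}j_{\ell'}-D_\ell,\qquad r_\ell:=H_\ell-H_{\ell+1},\qquad\Pi:=\sum_\ell j_\ell H_\ell.$$
We think of $r_\ell$ as the number of holes at level $\ell$. We have $0\leq r_\ell\leq j_\ell$, $\sum r_\ell=R$ and $\sum j_\ell=N$. So $0\leq\Pi\leq NR$. We will show that $\Pi$ increases by more than this along the chain.

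\medskip\noindent\emph{Step 3: One level in one window.}

Let $T:=\lfloor\kappa p/30\rfloor$, and consider a {\it window} of $T$ consecutive components, renumbered $E_1,\dots,E_T$. Unprimed quantities refer to the point preceding the window, and primed ones to its last point.

Let $k_i\subset\CC$ be the algebraic closure of the field generated by the moduli of $(E_{i'},Q_{i'},P_{i'},M_{i'})$ for $i'\leq i$. Let $y_i$ be the transcendence degree of $k_i$ over $k_{i-1}$. Then $\sum y_i\geq2T$.

Put $e_i:=4$ if the hypothesis of Lemma~\ref{rank}(1) holds for $E_i$ over $k_{i-1}$. Put $e_i:=2$ if only that of \ref{rank}(2) holds, and $e_i:=0$ otherwise. Put $\epsilon_i:=1$ if $E_i$ is special, and $\epsilon_i:=0$ if not. Checking the cases $y_i=3$, $y_i=2$ and $y_i\leq1$ gives
$$e_i-\epsilon_i\geq\tfrac32+\tfrac52(y_i-2).$$
So $e:=\sum e_i$ satisfies
\begin{equation}\label{threehalves}
\tfrac32T+\sum\epsilon_i\leq e\leq4T.
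\end{equation}

Let $m_\ell^+$ count the passages of a pair from sum $\ell-1$ to sum $\ell$ under the moves of the window, and $m_\ell^-$ the reverse passages. Then
$$H'_\ell-H_\ell=m_\ell^+-m_\ell^-+D_\ell-D'_\ell.$$
Choose a subspace of $\mathcal K$ whose aspect on $E_T$ is the space counted by $D'_\ell$. By Lemma~\ref{node} and \ref{ell}(2), all its earlier aspects have levels at least $\ell$. So $D'_\ell\leq D_\ell$, and
\begin{equation}\label{weak}
H'_\ell-H_\ell\geq-m_\ell^-.
\end{equation}

Now assume that $|\ell|\geq2$ and $j_\ell\geq\kappa p$. An element of the subspace with level exactly $\ell$ before the window is steady on each $E_i$. By Lemma~\ref{node}, its coefficients on all the $E_i$ are determined linearly by its initial form, which has $j_\ell$ possible terms, and by the hidden coefficients.

We bound the number of hidden coefficients. If $c_\nu\neq0$ on $E_i$, then $\sigma_\nu$ lies in the aspect of $V$, as one sees by taking the coefficient of $\tau_{\ell-\nu}$. Moreover $\ell-\nu\in B_i$. So at most $m_\ell^+$ coefficients $c_\nu$ can be nonzero. If $c_{\nu+m}\neq0$, then $\nu+\ell-1\in A_i$. So the number $x_\ell$ of such coefficients that can be nonzero satisfies $\sum_\ell x_\ell\leq pT$.

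We claim that being a relation on each $E_i$ imposes at least $e$ conditions on these unknowns. Restrict the equations to the set $I$ of initial indices that are exceptional for no $E_i$. Then $|I|\geq26T$. On $\CC^I$, passing from the entry form to the exit form on $E_i$ is an invertible diagonal map defined over $k_i$. So the equations from $E_1,\dots,E_{i-1}$, written in terms of the entry form on $E_i$, span a space defined over $k_{i-1}$. If its dimension is at least $4T$, the claim holds. If not, we add the equations $1$ and $a$ and apply Lemma~\ref{rank}, which gives $e_i$ new equations. This proves the claim.

Thus $D'_\ell\leq D_{\ell+1}+j_\ell+m_\ell^++x_\ell-e$. Since $D_\ell=D_{\ell+1}+j_\ell-r_\ell$, we get
\begin{equation}\label{strong}
H'_\ell-H_\ell\geq e-r_\ell-m_\ell^--x_\ell.
\end{equation}

\noindent\emph{Step 4: Summation.}

We first check that, at the start of each window, the levels with
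$$|\ell|\geq2,\qquad j_\ell\geq\kappa p,\qquad r_\ell\leq\kappa T$$
contain at least $0.99N$ pairs.

An element of $A$ or $B$ starts below $3w$ and ends at or above $-2w$. So it needs at least $w$ moves to visit the complement of $[-3w,4w]$. By (\ref{moves}), the elements that do so occur in at most $6g$ pairs. The remaining pairs occupy at most $15w\leq300s$ levels, and at most $300\kappa N$ of them lie in levels with $j_\ell<\kappa p$. The levels with $r_\ell>\kappa T$ contain at most $pR/(\kappa T)\leq120g/\kappa^2$ pairs. Those with $|\ell|\leq1$ contain at most $3p$. By (\ref{sizes}), these bounds add up to less than $0.01N$.

Now write
$$\Pi'-\Pi=\sum_\ell j_\ell(H'_\ell-H_\ell)+\sum_\ell(j'_\ell-j_\ell)H'_\ell.$$
A move in $A$ shifts pairs with distinct sums. So it changes the second sum by at most $R$, and, if downward, it contributes at most $N$ to $\sum j_\ell m_\ell^-$. For a move in $B$, both amounts are at most $p^2$. Also $\sum j_\ell x_\ell\leq p^2T$. Finally, the terms $j_\ell(e-r_\ell)$ over the levels singled out above add up to at least $N(e-0.05T)$.

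Apply (\ref{strong}) at those levels and (\ref{weak}) at the others. Add over $\lfloor n/T\rfloor$ consecutive windows, noting that $T=o(g)$. By (\ref{moves}) and (\ref{threehalves}),
$$NR\geq N\big(1.45n+G-o(g)\big)-N(G+40\eta N)-3gR-7gp^2.$$
The terms in $G$ cancel. Dividing by $N$ and using (\ref{sizes}), we get $R\geq1.45n-0.01g>1.2g$. This contradicts (\ref{upper}).\qed

\begin{claim}\label{bound}{\bf Corollary.}
Put $\alpha:=\log_{10}(1+\theta)$ and $h_0:=\max(g_0,30c+10)$. Then
$$\Omega(g,c)\leq\max\big(g\log^2g,\ h_0^{2+\alpha}g^{-\alpha}\big).$$
\end{claim}

\proof Apply Proposition~\ref{decay} until the genus falls below $h_0$. This takes at least $\log_{10}(g/h_0)$ steps, and the weights are then at most $h_0^2$.\qed

\section{Unobstructedness}\label{s6}

\begin{claim}\label{exact}{\bf Proposition.}
Let $W\subseteq\Pc_g$ be irreducible and closed, and suppose that its image in $\M_{g,1}$ contains an essential subvariety of codimension $c$. Assume that $\codim W\leq\wt(W)$ and $d_2(W)>0$. Then, whenever $g>h\geq\max(2,3c+1)$,
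$$\Big\lfloor\frac{g-h}{2}\Big\rfloor\leq3\,\Omega(h,c).$$
\end{claim}

\proof Define
$${\rm ex}(W):=\wt(W)-\codim W,$$
$$\Psi(W):=\max\{\ell+d_\ell(W)\mid\ell\geq2,\ d_\ell(W)>0\}.$$
We will construct $W'\subseteq\Pc_{g-1}$ satisfying the same hypotheses, such that neither number decreases.

Extend $\Pc_g$, as in \ref{aspects}, over the boundary divisor $\M_{g-1,1}\times\M_{1,2}$ of curves $X\cup E$. The closure of $W$ meets the new boundary in pure dimension $\dim W-1$. By Proposition~\ref{tail} and properness, for each $(E,Q,P)$ the image of some component of this intersection contains $Z'\times\{E\}$, with $Z'$ essential of codimension $c$. One component $W_1$ serves for a dense set of $E$, and so dominates $\M_{1,2}$.

Let $W'$ be the closure of the image of $W_1$ in $\Pc_{g-1}$, and let $f\leq3$ be the dimension of the general fiber of $W_1\to W'$. Then
$$\codim W'=\codim W-3+f.$$
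A very general point of $W_1$ is the limit of a family as in \ref{aspects}, with $n=1$ and with generic point in any given dense open subset of $W$. By Lemma~\ref{node} and \ref{ell}(1), we have $\wt(W')\geq\wt(W)$ if $E$ is not special. If it is special, we have $\wt(W')\geq\wt(W)-1$ and $f\leq2$.

So ${\rm ex}(W')\geq{\rm ex}(W)$. If equality holds, then the general fiber of $W_1\to W'$ consists either
\begin{enumerate}
\item[(a)] of all $(E,Q,P,M)$, or
\item[(b)] of all those that are special of one fixed index $\nu$.
\end{enumerate}

By Lemma~\ref{node} and \ref{ell}(2), relations of level at least $\ell$ have aspects of level at least $\ell$ on $X$. So $d_\ell(W')\geq d_\ell(W)$, and $\Psi(W')\geq\Psi(W)$. If $d_\ell(W')=d_\ell(W)$, every relation of level exactly $\ell$ on $X$ is such an aspect. Its leading form is then the entry form of a steady relation on $E$.

Repeat the construction to get $W''$. We claim that ${\rm ex}+\Psi$ is larger on $W''$ than on $W$. Suppose not, and let $\ell$ attain $\Psi(W)$. Then $d_\ell$ is the same on $W$, $W'$ and $W''$. On each of them $d_{\ell+1}<d_\ell$, since otherwise $\ell+1+d_{\ell+1}$ would exceed $\Psi$. So relations of level exactly $\ell$ exist at the general points of $W'$ and $W''$.

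Their leading forms depend only on the point of $W'$ or $W''$, and not on the elliptic component. By Lemma~\ref{fixed}(1), both steps are therefore of type (b), with indices $\nu$ and $\nu'$, say.

Apply Lemma~\ref{fixed}(2) to the first step. On a dense open subset of $W'$, every leading form of a relation of level $\ell$ vanishes at $\nu$ and is invariant under $a\mapsto2\nu+m-a$. The exit form of a steady relation in the second step is a limit of such forms, so it has these two properties as well. By the same lemma, it is also invariant under $a\mapsto2\nu'+m-a$ and nonzero at $\nu'$. A nonzero sequence of finite support has at most one center of symmetry. So $\nu=\nu'$, a contradiction which proves the claim.

After $g-h$ steps we reach $W^*\subseteq\Pc_h$ with
$${\rm ex}(W^*)+\Psi(W^*)\geq\lfloor(g-h)/2\rfloor.$$
By \ref{weights}, the left side is at most $3\wt(W^*)$. The image of $W^*$ contains an essential subvariety of codimension $c$, so $\wt(W^*)\leq\Omega(h,c)$ by semicontinuity.\qed

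\begin{claim}\label{main}{\bf Theorem.}
There are absolute constants $\varepsilon>0$ and $g_1$ such that the following holds for all $g\geq g_1$, all $r\geq0$ and all $d$. Let $\G$ be an irreducible component of $\G^r_d$ whose image in $\M_g$ has codimension $c\leq g^{1/2+\varepsilon}$. Then the general point of $\G$ is unobstructed. In particular, $\G^r_d$ is generically smooth along $\G$, of dimension $3g-3+\rho$.
\end{claim}

\proof Let $(C,L_0,V)$ be a general point of $\G$, and put $n_i:=h^i(L_0)$. We may assume that $n_1>0$. The reduced preimage in $\G^r_d$ of the locus where $h^0=n_0$ is a Grassmann bundle over that locus. So the image of $\G$ in the universal Picard variety is a component of the determinantal locus where $h^0\geq n_0$. It therefore has codimension at most $n_0n_1$.

Let $W\subseteq\Pc_g$ consist of the triples $(C,P,L_0((g-1-d)P))$, with $(C,L_0)$ in this image and $P$ arbitrary. The tensors in $H^0(L_0)\otimes H^0(\w_C\otimes L_0^{-1})$ have level at least 1. Hence
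$$\codim W\leq n_0n_1\leq\wt(W).$$
The image of $W$ in $\M_{g,1}$ is essential of codimension $c$, by Proposition~\ref{nonzero}.

Suppose that the general point of $\G$ is obstructed. A relation among the above tensors vanishes at $(P,P)$, so its level is at least 2. Thus $d_2(W)>0$, and Proposition~\ref{exact} applies.

Take $\varepsilon:=\alpha/6$ and $h:=\lceil g/\log^3g\rceil$. For large $g$ we have $h\geq3c+1$. Since $(\frac12+\varepsilon)(2+\alpha)-\alpha<1$, Corollary~\ref{bound} gives $\Omega(h,c)=o(g)$, uniformly in $c\leq g^{1/2+\varepsilon}$. This contradicts Proposition~\ref{exact}.\qed

\begin{claim}\label{cor}{\bf Corollary.}
Let $g\geq g_1$.
\begin{enumerate}
\item Let $\mathcal H$ be a component of the Hilbert scheme whose general member $C$ is a smooth, connected, nondegenerate curve of genus $g$ and degree $d$ in $\PP^r$. If its image in $\M_g$ has codimension at most $g^{1/2+\varepsilon}$, then $H^1(N_{C/\PP^r})=0$. So $\mathcal H$ is generically reduced, of dimension $(r+1)d-(r-3)(g-1)$.
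\item If $0<-\rho\leq g^{1/2+\varepsilon}$, then every component of $\M^r_{g,d}$ has codimension exactly $-\rho$.
\end{enumerate}
\end{claim}

\proof An open subset of $\mathcal H$ is a ${\rm PGL}_{r+1}$-bundle over an open subset of a component of $\G^r_d$. Let $\Sigma$ be the sheaf of differential operators of order at most one on $L=\mathcal O_C(1)$. The exact sequence
$$0\to\Sigma\to V^\vee\otimes L\to N_{C/\PP^r}\to0$$
identifies $H^1(N_{C/\PP^r})^\vee$ with the space of relations in $V\otimes H^0(\w_C\otimes L^{-1})$. Statement 1 follows.

Every component of $\M^r_{g,d}$ has codimension at most $-\rho$, by \cite{St}, Thm.~0.1. It is the image of a component of $\G^r_d$, which has dimension $3g-3+\rho$ by Theorem~\ref{main}. This gives Statement 2.\qed

\end{document}
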